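\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\nn}{\mathfrak n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\p}{\partial}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\End}{\operatorname{End}}

\title{On nilpotents in quantum K-theory\\ and quantum cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\bf 0. Introduction.}
Let $X$ be a connected complex projective manifold of dimension $n\ge 1$. Its even cohomology $H=\bigoplus H^k$, where $H^k:=H^{2k}(X,\CC)$, is graded, so a product of $k$ nilpotent classes lies in $H^{\ge k}$. For the quantum product this argument is lost. The parameters of quantum cohomology have degrees of both signs, and quantum K-theory has no grading at all, as Givental pointed out when he introduced it \cite[Section 5(b)]{G1}. In general, deforming an algebra can make its nilpotents longer: $\CC[u,v]/(u^2,v^2)$ deforms into $\CC[u]/(u^4)$.

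We show that the classical bound on nilpotents survives for every $X$. The role of the grading is taken over by Adams operations in quantum K-theory.

Denote by $QH(X)$ the big quantum cohomology algebra $(H,*)$ at the generic point. Its ground field is the fraction field of $\CC[t][[Q]]$, where $Q^\beta$ runs over the effective curve classes and $t$ stands for linear coordinates on $H^{\ge 2}$. (The coordinate on $H^0$ does not enter the product, and those on $H^1$ are absorbed in $Q$.) Call a homogeneous class $a$ of positive degree {\em inert} if $a*c=a\cup c$ for all $c\in H$. By a theorem of Koll\'ar and Ruan \cite{Ko,R}, the point class $\pt$ is inert if and only if $X$ is not uniruled.

\medskip

{\bf Main Theorem.} {\em Let $\nn$ be the nilradical of $QH(X)$.

(i) For every $k$ we have $\dim \nn^k\le \dim H^{\ge k}$. In particular, $\nn^{n+1}=0$.

(ii) If $X$ is uniruled, then $\nn^n=0$.

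(iii) If $X$ is not uniruled, then $\nn^n$ consists of multiples of $\pt$. If also $n\ge2$, then $\nn^{n-1}$ lies in the span of $\pt$ and the inert classes in $H^{n-1}$.}

\medskip

The same bounds hold for the big quantum K-ring. They are sharp: (i) is an equality when $X$ has no rational curves, and $\nn^{n-1}\neq 0$ when $X$ is the product of $\CC P^1$ with such a manifold. As a consequence, $\dim\nn^{n-1}$ is a birational invariant.

The non-reduced factors of $QH(X)$ are the subject of the theory of atoms \cite{KKPY}. The closest earlier results we know are the bounds of Pomerleano and Seidel \cite{PS1,PS2} on Jordan blocks associated with the small quantum connection of a monotone symplectic manifold. Together with Chen \cite{C}, they brought Katz's $p$-curvature method \cite{Ka} into the subject. The Main Theorem needs no positivity of $c_1$, and it applies to all even classes, including transcendental ones.

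Our proof is also $p$-adic. Rational Gromov--Witten invariants have denominators, so we use Euler characteristics instead and specialize the variable $q$ of quantum K-theory to a $p$-th root of unity. The geometric input is the adelic characterization of Givental and Tonita \cite{GT,G3}. In quasimap theory, the resulting link between $q$-difference operators and Adams operations was found by Koroteev and Smirnov \cite{KS} and by Bai and Lee \cite{BL}. Sections 1 and 2 adapt these known ideas to our setting. The new steps, in Sections 3 and 4, are a filtration defined by letting $p\to\infty$ and a rigidity property of poles at $q=1$.

We do not prove the converse of (ii), and we do not settle the symplectic invariance of the Kodaira dimension, towards which (iii) points. These problems are discussed in Section 6.

\medskip

{\bf 1. The fundamental solution.}
Identify $K^0(X)\otimes\CC$ (topological K-theory) with $H$ by the Chern character. The Adams operation $\Psi^m$ acts on $H^k$ by $m^k$. We use the same letter for a class and for the operator of classical multiplication by it. Fix a basis $\phi_1,\dots,\phi_r$ of the lattice $K^0(X)/\text{torsion}$. Integrality of vectors and matrices refers to this basis. For all large primes $p$, the grading of $H$ is defined on the localization of the lattice at $p$.

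Put $\Lambda=\CC[[Q,s_1,\dots,s_r]]$ and write $x^\alpha$ for the monomials in $Q$ and $s$. This is a $\lambda$-algebra with $\Psi^m(x^\alpha)=x^{m\alpha}$. We write $f(x^m)$ for the result of this substitution in a series $f$. Choose an injective real linear function $\nu$ on the lattice of exponents, given by an ample real class on the $Q$'s and by positive weights on the $s_i$. For a ring $R$, let $R((x))$ be the ring of series $\sum c_\alpha x^\alpha$ with finitely many terms below each value of $\nu$. The {\em leading term} of a series is the one with the least $\nu$. Both $\CC((x))$ and its subring
\[ \Bbbk:=\bigcup_{N\ge1}\ \ZZ[1/N]((x)) \]
are fields.

The permutation-equivariant J-function of \cite{G3} is
\[ J({\bf t})=1-q+{\bf t}+\sum_{\beta,l,i}Q^\beta\phi^i
\Big\langle \frac{\phi_i}{1-qL},{\bf t},\dots,{\bf t}\Big\rangle^{S_l}_{0,1+l,\beta}. \]
Here $\{\phi^i\}$ is the dual basis and $L$ is the cotangent line at the first marked point. The correlators are the $S_l$-invariant parts of Euler characteristics taken with Lee's virtual structure sheaf \cite{L}.

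Take ${\bf t}=\sum s_i\phi_i$. Adjoin a variable $\epsilon$ with $\epsilon^2=0$ and $\Psi^m\epsilon=0$ for $m>1$, and define the matrix $T(x,q)$ by
\[ J({\bf t}+\epsilon a)=J({\bf t})+\epsilon\,T(a). \]
This is the permutation-equivariant version of the fundamental solution in \cite[Section 4]{G1}. Its constant term is $1$. The entries of its other coefficients have the form $\sum_{j\ge0} q^j\chi(V\otimes L^j)$, where the Euler characteristic is an integer-valued quasi-polynomial in $j$. These entries are therefore rational functions of $q$ which have integer Taylor coefficients at $0$, vanish at $\infty$, and have poles only at roots of unity. The same is true for $T^{-1}$.

We use the following results, the first two of which hold for general complete $\lambda$-algebras of coefficients.

\smallskip

(A) \cite{G3} The Laurent expansion of $J({\bf t})$ at $q=1$ lies in the Lagrangian cone of fake quantum K-theory. Denote by $\mathcal T$ the tangent space to the cone at this point.

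(B) \cite{G3} If $\zeta\ne1$ is a primitive $m$-th root of unity, then the expansion at $q=1$ of $J({\bf t})(\zeta q^{1/m})$ lies in the span of $\Delta_\zeta\Psi^m(\mathcal T)$ over the coefficient ring. Here $\Psi^m$ also acts on the coefficients and sends $q$ to $q^m$, and $\Delta_\zeta$ is an invertible element of $H[[q-1]]$.

(C) \cite{Co,GT,G2} Put $q=e^{-z}$. The fake cone is obtained from the cone of cohomological Gromov--Witten theory by multiplication by an invertible class $\Delta\in H((z))$. Its tangent spaces have the form $\Delta S_\tau H[[z]]$, where $S_\tau=1+O(1/z)$ is the fundamental solution of quantum cohomology at a point $\tau$. It satisfies $z\p_cS=S\circ(c\,*)$, the divisor equation, and $S^\dagger(-z)S(z)=1$. Here $\dagger$ is the adjoint for the Poincar\'e pairing.

\smallskip

Apply these to $J({\bf t}+\epsilon a)$. By (A), the columns of $T$ lie in $\mathcal T$. They form a basis of $\mathcal T$, because they do so at $x=0$, where $J=1-q$ and $\mathcal T=H[[z]]$. Hence
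\begin{equation}\label{one}
T=\Delta\,S_\tau\,G ,
\end{equation}
where $\tau=\tau(x)\in H\otimes\Lambda$, $\tau(0)\in H^{\ge1}$, and $G(x,z)$ is an invertible matrix of power series in $x$ and $z$.

Since $\Psi^m$ kills $\epsilon$, the space in (B) does not depend on $a$. So it contains the columns of $T$, and again they form a basis. Returning to the original variable $q$, we get
\begin{equation}\label{two}
T\,\Phi=\Delta_\zeta\,\Psi^m\,T^{(m)},\qquad T^{(m)}:=T(x^m,q^{m^2}),
\end{equation}
where $\Phi(x,q)$ is an invertible matrix of power series in $x$ and $q-\zeta$. From now on $\Psi^m$ means the operator on $H$ only. In particular, there is $\varepsilon>0$, independent of $m$, such that $T$ is regular at $q=\zeta$ modulo monomials with $\nu\ge m\varepsilon$.

At $Q=0$ we have $T=1+\sum s_i\phi_i/(1-q)+O(s^2)$ and $S_\tau=e^{\tau/z}$. Thus (\ref{one}) gives $\p\tau/\p s_i=\phi_i$ at $x=0$, so the $s_i$ are formal coordinates on $H$. Substitution of $\tau(x)$ therefore embeds the ground field of $QH(X)$ into $\CC((x))$. We may and will prove the Main Theorem for the algebra $H((x))$ with the product $*=*_{\tau(x)}$.

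\medskip

{\bf 2. Difference operators.}
Let $\lambda$ be a pair consisting of a line bundle $P$ on $X$ and a vector in $\ZZ^r$. It defines an integer linear function $\lambda\cdot\alpha$ on exponents. Put
\[ \p_\lambda x^\alpha=(\lambda\cdot\alpha)x^\alpha,\qquad \sigma_\lambda=q^{\p_\lambda},\qquad
D=c_1(P),\qquad \xi_\lambda=D+\p_\lambda\tau . \]
By the divisor equation,
\begin{equation}\label{three}
(z\p_\lambda+D)\circ S_\tau=S_\tau\circ(z\p_\lambda+\xi_\lambda *).
\end{equation}
Introduce the commuting $q$-difference operators (compare \cite{GT,IMT})
\[ \cA_\lambda:=T^{-1}\circ P^{-1}\sigma_\lambda\circ T=A_\lambda(x,q)\,\sigma_\lambda . \]

{\bf Lemma.} {\em The coefficients of $A_\lambda$ are matrices over $\ZZ[q,q^{-1}]$. The value $B_\lambda:=A_\lambda(x,1)$ equals
\[ G_0^{-1}\exp(-\xi_\lambda *)\,G_0,\qquad\text{where } G_0=G(x,0). \]
At a primitive $m$-th root of unity $q=\zeta$, the operator $\cA_\lambda^m$ is the matrix $\Phi(x,\zeta)\,B_\lambda(x^m)\,\Phi(x,\zeta)^{-1}$.}

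\medskip

{\em Proof.} Near $q=1$ we have $P^{-1}\sigma_\lambda=\exp(-D-z\p_\lambda)$. So (\ref{one}) and (\ref{three}) show that $A_\lambda$ is regular at $q=1$, and they give its value.

Near $\zeta$ put $q=\zeta e^{-z}$, $x'=x^m$ and $z'=m^2z$, so that $T^{(m)}=T(x',e^{-z'})$. On functions of $x'$ we have
\[ (\Psi^m)^{-1}\circ P^{-1}\sigma_\lambda\circ\Psi^m=\exp\big(-(D+z'\p'_\lambda)/m\big), \]
where $\p'_\lambda$ is taken in the variables $x'$. By (\ref{one}) and (\ref{three}), this operator stays regular after conjugation by $T^{(m)}$. Then (\ref{two}) shows that $A_\lambda$ is regular at $\zeta$. The $m$-th power of the displayed operator is $\exp(-D-z'\p'_\lambda)$, which gives the last assertion.

Thus the coefficients of $A_\lambda$ are rational functions with no poles except at $0$ and $\infty$. Their expansions at $0$ are integral because those of $T^{\pm1}$ are. $\square$

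\medskip

Let $\cB$ be the commutative $\Bbbk$-algebra of matrices generated by the $B_\lambda$. The algebra $\cB\otimes_\Bbbk\CC((x))$ is a finite-dimensional space of matrices over a complete field, so it contains the convergent series $\log B_\lambda$. The $\xi_\lambda$ include all $s_i\,\p\tau/\p s_i$ and hence span $H((x))$. Therefore
\begin{equation}\label{four}
\cB\otimes_\Bbbk\CC((x))=\{\,G_0^{-1}(w\,*)\,G_0\ :\ w\in H((x))\,\}.
\end{equation}
In other words, $\cB$ is a form of $QH(X)$ with only finitely many primes in its denominators.

At $x=0$ the product $*$ is classical, and by (\ref{one}) so is the operator $G_0$. Hence the leading term of any non-zero element of the algebra (\ref{four}) has the form $x^\alpha b$, where $b$ is classical multiplication by a class. We call $b$ the {\em leading class} of this element.

\medskip

{\bf 3. The Adams filtration.}
Let $p$ be a prime, $\zeta$ a primitive $p$-th root of unity, and $\pi=1-\zeta$. Then $p$ is a unit multiple of $\pi^{p-1}$. The map
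\[ \Sigma_p(Y):=\Phi(x,\zeta)\,Y(x^p)\,\Phi(x,\zeta)^{-1} \]
is a ring homomorphism, and by the Lemma it takes $B_\lambda$ to a matrix over $\ZZ[\zeta][[x]]$. So for a fixed $Y\in\cB$ and all large $p$, the coefficients of $\Sigma_p(Y)$ lie in $\ZZ_{(p)}[\zeta]$. Define
\[ F^k:=\{\,Y\in\cB:\ \text{for some $c$, }\ \Sigma_p(Y)\equiv 0 \bmod \pi^{pk-c}\ \text{ for all large } p\,\}. \]
These are ideals, and $F^kF^l\subset F^{k+l}$. In the classical ring $\Sigma_p$ becomes $\Psi^p$, and the same definition gives $H^{\ge k}$.

\medskip

{\bf Proposition 1.} {\em Every nilpotent element of $\cB$ lies in $F^1$.}

\medskip

{\em Proof.} The nilradical of $\cB$ is generated by the nilpotent parts of the $B_\lambda$. Fix $\lambda$ and omit it from the notation. Let $B=B_s+B_n$ be the Jordan decomposition over $\Bbbk$. We will show that
\[ N:=\Sigma_p(B_n)\equiv0\mod \pi^{p-r^2} \]
for all large $p$.

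Let $\cO$ be the $\pi$-adic completion of $\ZZ_{(p)}[\zeta]((x))$. It is a complete discrete valuation ring with residue field $\mathbb F_p((x))$. Set $q=\zeta$. Then $\sigma$ is an automorphism of $\cO$ which is the identity modulo $\pi$, and $A$ is invertible over $\cO$. We have
\[ C:=\cA^p=C_s+N,\qquad C_s:=\Sigma_p(B_s). \]
The matrix $C_s$ is a polynomial in $C$ with $\sigma$-invariant coefficients, so it commutes with $\cA$. For large $p$, the minimal polynomial of $B_s$ becomes, after the substitution $x\mapsto x^p$, a polynomial over $\cO$ with invertible discriminant. Hence over a finite unramified extension $\cO'$ of $\cO$, the lattice $(\cO')^r$ is the direct sum of the eigenlattices $M_i$ of $C_s$.

Let $E$ be the space of matrices over $\cO[1/\pi]$ which commute with $C_s$. Conjugation by $\cA$ is a $\sigma$-semilinear operator $\kappa$ on $E$. It preserves integrality, and $\kappa^p$, which is conjugation by $C$, is unipotent on $E$. Put $\nabla=(1-\kappa)/\pi$. Then
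\[ \nabla(fy)=\sigma(f)\nabla y+\frac{f-\sigma f}{\pi}\,y \qquad (f\in\cO,\ y\in E), \]
and
\begin{equation}\label{five}
1-\kappa^p=\prod_{j=0}^{p-1}(1-\zeta^j\kappa)
=\pi^p\prod_{j=0}^{p-1}\Big(\frac{1-\zeta^j}{\pi}+\zeta^j\nabla\Big).
\end{equation}
Since $1-\kappa^p$ is nilpotent, $\nabla$ satisfies a monic equation over $\ZZ[\zeta]$.

Now we use the saturation argument of G\'erard and Levelt \cite{GL}. For an integral $y\in E$, the module $M=\sum_{j\ge0}\cO\,\nabla^jy$ is finitely generated, $\nabla$-invariant, and of rank at most $r^2$. In $M/\pi M$ the spans of $y,\nabla y,\dots,\nabla^jy$ increase strictly with $j$ until they stabilize. By Nakayama's lemma, $M$ is generated by the $\nabla^jy$ with $j<r^2$. Thus $\pi^{r^2}M$ consists of integral matrices. It follows from (\ref{five}) that $y\equiv CyC^{-1}$ modulo $\pi^{p-r^2}$, that is,
\[ [N,y]\equiv0\mod\pi^{p-r^2}. \]
By linearity this holds for all $y\in\bigoplus\End(M_i)$.

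Since $N$ is nilpotent, it kills some primitive vector $u\in M_i$. For any $w\in M_i$ there is $y\in\End(M_i)$ with $yu=w$. Then $Nw=[N,y]u\equiv 0$ modulo $\pi^{p-r^2}$. $\square$

\medskip

For a rational class $a\in H^k$ put
\[ W_a(x,q):=T^{-1}\,a\,T=\sum_\gamma W_{a,\gamma}(q)\,x^\gamma . \]
Since $\Psi^m a(\Psi^m)^{-1}=m^ka$, formula (\ref{two}) gives, near a primitive $m$-th root of unity,
\begin{equation}\label{six}
m^k\,W_a(x,q)=\Phi\,W_a(x^m,q^{m^2})\,\Phi^{-1}.
\end{equation}

{\bf Proposition 2.} {\em The leading class $b$ of a non-zero $Y\in F^k$ lies in $H^{\ge k}$. If $b\in H^k$, then the orders of the poles of the $W_{b,\gamma}$ at $q=1$ are bounded independently of $\gamma$.}

\medskip

{\em Proof.} Let $x^\alpha b$ be the leading term of $Y$, and write $b=\sum b_j$ with $b_j\in H^j$. These classes are rational. There is $\varepsilon>0$, independent of $p$, such that
\[ x^{-p\alpha}\,Y(x^p)\equiv b\qquad\text{and}\qquad\Phi\equiv T^{-1}\Delta_\zeta\Psi^p \]
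modulo monomials with $\nu\ge p\varepsilon$. So for a fixed $\gamma$ and all large $p$, the coefficient of $x^{p\alpha+\gamma}$ in $\Sigma_p(Y)$ equals
\[ \sum_j p^j\,W_{b_j,\gamma}(\zeta). \]
This is divisible by $\pi^{pk-c}$, where $c$ depends on neither $p$ nor $\gamma$.

For $\gamma=0$ the sum is $\sum p^jb_j$. If $b_j\ne0$, then $(p-1)j\ge pk-c$ for all large $p$, and so $j\ge k$.

If $b=b_k$, we find that the $\pi$-adic valuation of $W_{b,\gamma}(\zeta)$ is at least $k-c$. For a fixed function $f\in\QQ(q)$ and all large $p$, the valuation of $f(\zeta)$ equals the order of $f$ at $q=1$. Hence every $W_{b,\gamma}$ has order at least $k-c$ at $q=1$. $\square$

\medskip

{\bf 4. Bounded poles are absent.}
The exponent $m^2$ in (\ref{six}) turns a pole at $q=1$ into a pole at $q=\zeta$ whose leading coefficient is $p$-adically large. In the top two degrees this is incompatible with the integrality of Euler characteristics, unless the pole orders at $q=1$ grow without bound.

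\medskip

{\bf Proposition 3.} {\em Let $a\in H^k$ be a rational class with $k\ge1$.

(a) If $a$ is inert, then $W_a=a$, the operator $a$ commutes with $G_0$, and $a\in F^k$.

(b) If $k\ge n-1$ and the poles of the $W_{a,\gamma}$ at $q=1$ have bounded order, then $a$ is inert.}

\medskip

{\em Proof.} Put $U=S_\tau^{-1}aS_\tau$, so that $W_a=G^{-1}UG$. We have $U=a+O(1/z)$, and $U=a$ at $x=0$. By (\ref{three}) and the unitarity of $S_\tau$,
\begin{equation}\label{seven}
z\p_\lambda U=[U,\xi_\lambda*],\qquad U^\dagger(z)=U(-z).
\end{equation}

(a) The operator $a$ coincides with $a\,*$, so it commutes with all $\xi_\lambda*$. If $U-a$ had a leading term $x^\gamma u$, then $\gamma\ne0$ and $z(\lambda\cdot\gamma)u=[u,D]$ for all $\lambda$. This is impossible because $D$ is nilpotent. So $U=a$, and $W_a=G^{-1}aG$ is regular at $q=1$.

By (\ref{six}), $W_a$ is then regular at all roots of unity. It has no other poles and tends to $a$ as $q\to\infty$, so $W_a=a$. Consequently $a=G_0^{-1}(a\,*)G_0$. This rational matrix lies in the algebra (\ref{four}) and hence in $\cB$. Finally, (\ref{six}) gives $\Sigma_p(a)=p^ka$, so $a\in F^k$.

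(b) Suppose that the largest order of a pole is $d>0$. By (\ref{seven}), the coefficient of $z^{-d}$ in $U$ commutes with all $\xi_\lambda*$. It is therefore the operator $w\,*$ for some $w\ne0$. This operator is self-adjoint, and the second formula in (\ref{seven}) shows that {\em $d$ is even}. The matrix
\[ Y:=(1-q)^dW_a\big|_{q=1}=G_0^{-1}(w\,*)G_0 \]
has rational coefficients. Let $x^\alpha b$ be its leading term.

Take $m=p$ in (\ref{six}), multiply by $(1-q^{p^2})^d$, let $q\to\zeta$, and compare the coefficients of $x^{p\alpha}$. Since $(1-q^{p^2})/(1-q^p)$ tends to $p$, we obtain
\begin{equation}\label{eight}
p^{k+d}R(\zeta)=\Psi^p(b),\qquad\text{where}\quad R(q):=(1-q^p)^d\,W_{a,p\alpha}(q).
\end{equation}

We claim that $R(\zeta)$ is $p$-integral for large $p$. The function $R$ has no pole at $q=1$, by the choice of $d$. It has none at the primitive $p$-th roots of unity, by (\ref{six}). It has none at roots of unity of order $p^j$ with $j\ge2$, because $T$ is regular there modulo monomials with $\nu\ge p^2\varepsilon$, and $p^2\varepsilon>\nu(p\alpha)$. Its Taylor coefficients at $0$ are $p$-integral. So $R$ is a $p$-integral polynomial divided by cyclotomic polynomials whose orders are not powers of $p$. The value of such a cyclotomic polynomial at $\zeta$ is congruent modulo $\pi$ to its value at $1$, which is prime to $p$. This proves the claim.

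By (\ref{eight}), $\Psi^p(b)$ is divisible by $p^{k+d}$ for all large $p$. Hence $b\in H^{\ge k+d}$. But $b\ne0$ and $k+d\ge(n-1)+2$, a contradiction.

Thus $U$ has no pole at $z=0$, which means that $U=a$. By (\ref{seven}), the operator $a$ commutes with $c\,*$ for every $c$. Applying both compositions to $1$ gives $a\cup c=c*a$. $\square$

\medskip

{\bf 5. Conclusion of the proof and consequences.}
We can now describe the filtration. Let $I^k$ be the $\QQ$-span of the rational inert classes of degree at least $k$. Inertness is a system of linear equations with rational coefficients, so $I^k\otimes\CC$ contains all inert classes of these degrees.

\medskip

{\bf Theorem.} {\em The ideal $F^1$ is the nilradical of $\cB$, and
\[ \dim_\Bbbk F^k\le\dim H^{\ge k}\quad\text{for all } k. \]
If $X$ is uniruled, then $F^n=0$. Otherwise $F^n=\Bbbk\cdot\pt$ and, for $n\ge2$, $F^{n-1}=I^{n-1}\otimes\Bbbk$.}

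\medskip

{\em Proof.} Send $Y\in F^k$ to the part of the vector $Y(1)$ of degree at least $k$. This map is $\Bbbk$-linear, and it is injective by Proposition 2. This proves the inequality. In particular $F^{n+1}=0$, so all elements of $F^1$ are nilpotent. The converse is Proposition 1.

Now let $k=n$, or let $k=n-1\ge1$ with $X$ not uniruled. In both cases $I^k$ contains all rational classes of degree greater than $k$. By Proposition 3(a), $I^k\otimes\Bbbk\subset F^k$. Choose a graded complement $H'$ to $I^k$ in the rational even cohomology.

If the inclusion were strict, there would be a non-zero $Y\in F^k$ with $Y(1)\in H'\otimes\Bbbk$. By Proposition 2, its leading class $b$ lies in $H'\cap H^{\ge k}\subset H^k$, and $W_b$ has poles of bounded order at $q=1$. By Proposition 3(b), $b$ is inert, which contradicts $0\neq b\in H'$. Hence $F^k=I^k\otimes\Bbbk$. It remains to recall that $\pt$ is inert exactly when $X$ is not uniruled. $\square$

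\medskip

{\em Proof of the Main Theorem.} In characteristic $0$, the nilradical of a finite-dimensional algebra commutes with extension of the ground field. So after extending scalars to $\CC((x))$, the isomorphism (\ref{four}) identifies $\nn^k$ with $(F^1)^k\subset F^k$. By Proposition 3(a), it identifies each inert class $a$ with the operator $a$. The three assertions follow from the Theorem. $\square$

\medskip

{\bf Corollary 1.} {\em Assertions (i) and (ii) hold for the big quantum K-ring $(K^0(X)\otimes\CC,\bullet)$ of \cite{G1,L} at the generic point.}

\medskip

{\em Proof.} Statement (A) also holds for the ordinary J-function \cite{GT}. So the ordinary fundamental solution has a factorization (\ref{one}), in which $\tau$ is again a formal change of coordinates. This solution satisfies $(1-q)\p_iT=T\circ(\phi_i\bullet)$. Letting $z\to0$ gives $\phi_i\bullet=G_0^{-1}(\p_i\tau\,*)G_0$. The two generic algebras are therefore isomorphic after a field extension. $\square$

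\medskip

{\bf Corollary 2.} {\em For $n\ge2$, the numbers $\dim\nn^{n-1}$ and $\dim\nn^n$ are birational invariants of $X$. If some product of $n-1$ nilpotent elements of $QH(X)$ is non-zero, then $X$ is not rational.}

\medskip

{\em Proof.} Let $X'$ be the blow-up of $X$ along a smooth connected center $Z$ of codimension $c\ge2$. By Iritani's theorem \cite{I}, $QH(X')$ is isomorphic to $QH(X)\times QH(Z)^{c-1}$ over a common extension of the ground fields. Since $\dim Z\le n-2$, part (i) shows that the factors $QH(Z)$ contribute nothing to $\nn^{n-1}$ or $\nn^n$. The invariance follows by weak factorization \cite{AKMW}. The algebra $QH(\CC P^n)$ is semisimple, which gives the last assertion. $\square$

\medskip

{\bf Corollary 3.} {\em Let $X$ be not uniruled, and let $n\ge2$. Then every local factor of $QH(X)$, except possibly the one containing $\pt$, has a maximal ideal $\mathfrak m$ with $\mathfrak m^{n-1}=0$.}

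\medskip

{\em Proof.} The span of $I^{n-1}$ is an ideal on which all classes of positive degree act nilpotently. So it lies in a single local factor, and (iii) applies. $\square$

\medskip

{\bf 6. Some open questions.}

{\em (a) The converse of (ii).} We have shown that $F^n\ne0$ exactly when $X$ is not uniruled. Is it always true that $F^n=(F^1)^n$? If so, uniruledness would be a property of the abstract algebra $QH(X)$, namely $\nn^n=0$.

\medskip

{\em (b) The canonical volume.} For $X$ not uniruled, part (iii) turns the product of $n$ nilpotents into a symmetric $n$-linear form with values in the multiples of $\pt$. This form behaves like the intersection form of a minimal model: its partial products are curve classes which meet no rational curves in the virtual sense. We expect its value on the nilpotent part of the Euler vector field to be $(-1)^n$ times the volume of $K_X$. This would make the volume a symplectic deformation invariant, and would be a step towards the invariance of the Kodaira dimension asked for in \cite{W}. A main obstacle is to show that every divisor contracted by the minimal model program is detected by a non-zero Gromov--Witten invariant.

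\medskip

{\em (c) Almost K\"ahler manifolds.} In Sections 1--4, projectivity is used through the integrality of $T$ and the factorizations (\ref{one}) and (\ref{two}). A permutation-equivariant quantum K-theory of closed symplectic manifolds with these properties should extend the Main Theorem to them, with uniruledness understood in the sense of Gromov--Witten invariants.

\begin{thebibliography}{AKMW}

\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki, J. W\l odarczyk, {\em Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002).

\bibitem[BL]{BL} S. Bai, J. H. Lee, {\em Quantum Adams operations in quasimap K-theory}, preprint, 2025.

\bibitem[C]{C} Z. Chen, {\em On the exponential type conjecture}, preprint, 2024.

\bibitem[Co]{Co} T. Coates, {\em Riemann--Roch theorems in Gromov--Witten theory}, thesis, UC Berkeley, 2003.

\bibitem[GL]{GL} R. G\'erard, A. H. M. Levelt, {\em Invariants mesurant l'irr\'egularit\'e en un point singulier des syst\`emes d'\'equations diff\'erentielles lin\'eaires}, Ann. Inst. Fourier 23 (1973).

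\bibitem[G1]{G1} A. Givental, {\em On the WDVV-equation in quantum K-theory}, Michigan Math. J. 48 (2000), 295--304.

\bibitem[G2]{G2} A. Givental, {\em Symplectic geometry of Frobenius structures}, arXiv:math/0305409.

\bibitem[G3]{G3} A. Givental, {\em Permutation-equivariant quantum K-theory}, Parts III and IV, preprints, 2015; Part X, {\em Quantum Hirzebruch--Riemann--Roch in genus $0$}, SIGMA 16 (2020).

\bibitem[GT]{GT} A. Givental, V. Tonita, {\em The Hirzebruch--Riemann--Roch theorem in true genus-$0$ quantum K-theory}, MSRI Publications 62 (2014).

\bibitem[I]{I} H. Iritani, {\em Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem[IMT]{IMT} H. Iritani, T. Milanov, V. Tonita, {\em Reconstruction and convergence in quantum K-theory via difference equation}, Int. Math. Res. Not. (2015).

\bibitem[Ka]{Ka} N. Katz, {\em Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970).

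\bibitem[KKPY]{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, {\em Birational invariants from Hodge structures and quantum multiplication}, preprint, 2025.

\bibitem[Ko]{Ko} J. Koll\'ar, {\em Low degree polynomial equations: arithmetic, geometry and topology}, European Congress of Mathematics, Vol. I, Birkh\"auser, 1998.

\bibitem[KS]{KS} P. Koroteev, A. Smirnov, {\em Quantum K-theory of quiver varieties at roots of unity}, preprint, 2024.

\bibitem[L]{L} Y.-P. Lee, {\em Quantum K-theory I: Foundations}, Duke Math. J. 121 (2004).

\bibitem[PS1]{PS1} D. Pomerleano, P. Seidel, {\em The quantum connection, Fourier--Laplace transform, and families of $A_\infty$-categories}, preprint, 2023.

\bibitem[PS2]{PS2} D. Pomerleano, P. Seidel, {\em The quantum connection and its mod $p$ reduction}, arXiv:2606.28256.

\bibitem[R]{R} Y. Ruan, {\em Virtual neighborhoods and pseudo-holomorphic curves}, Turkish J. Math. 23 (1999).

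\bibitem[W]{W} J. Wu, {\em On the symplectic deformation invariance of Kodaira dimension for threefolds}, arXiv:2611.37066.

\end{thebibliography}
\end{document}
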